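\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title[The Borovik--Cherlin conjecture]{A proof of the Borovik--Cherlin conjecture on generically multiply transitive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
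We prove that a connected group of finite Morley rank acting faithfully, transitively and generically $(n+2)$-transitively on a set of Morley rank $n\geq1$ is $\PGL_{n+1}(K)$ acting on $\PP^n(K)$. This was known for $n\le2$, for algebraic and differential-algebraic groups, and under the Cherlin--Zilber conjecture. Our proof is unconditional. It follows that a connected definably primitive group on a set of rank $n$ has a base of size $2n+1$ and has rank at most $3n(n+1)/2$.
\end{abstract}

\maketitle

\section{Introduction}

A definable action of a group $G$ of finite Morley rank on a set $X$ is \emph{generically $t$-transitive} if $G$ has an orbit on $X^t$ whose complement has smaller rank than $X^t$. The action of $\PGL_{n+1}(K)$ on $\PP^n(K)$ is generically $(n+2)$-transitive. The Borovik--Cherlin conjecture \cite[Problem~9]{BC} says that this is the only extremal example. We prove it.

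\begin{theorem}\label{main}
Let $G$ be a connected group of finite Morley rank acting definably, faithfully, transitively and generically $(n+2)$-transitively on a set $X$ of Morley rank $n\ge1$. Then $(G,X)$ is definably isomorphic to $(\PGL_{n+1}(K),\PP^n(K))$ for a definable algebraically closed field $K$ of rank $1$.
\end{theorem}

\begin{corollary}\label{bound}
If a group of finite Morley rank acts definably and generically $t$-transitively on a set of rank $n\ge1$, then $t\le n+2$.
\end{corollary}

\begin{corollary}\label{base}
Let $G$ be a connected, definably primitive permutation group of finite Morley rank on a set of rank $n\geq1$. Then a generic $(2n+1)$-tuple has trivial stabilizer, and $\rk G\le 3n(n+1)/2$.
\end{corollary}

Corollary~\ref{bound} is Conjecture~2 of Borovik and Deloro \cite{BD}. Corollary~\ref{base} gives the linear bound on base size that is the first assertion of their Conjecture~1.

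\subsection*{Previous results}
Theorem~\ref{main} is due to Hrushovski for $n=1$ (see \cite[Theorem~11.98]{BN}) and to Alt{\i}nel and Wiscons for $n=2$ \cite{AW1}. Borovik and Cherlin \cite{BC} bounded the rank and the degree of generic transitivity of a definably primitive group by functions of $n$. Berkman and Borovik settled the case of primitive groups of affine type \cite{BB}. Alt{\i}nel and Wiscons proved the conjecture for $2$-transitive groups whose point stabilizer has a suitable projective quotient \cite{AW2}. They also proved $t\le n+2$ for generically sharply $t$-transitive actions in which the stabilizer of a generic $(t-1)$-tuple is an $L$-group \cite{AW4}.

Building on work of Popov \cite{Po}, Freitag and Moosa proved the conjecture for algebraic groups in characteristic $0$ \cite{FM}. Freitag, Jimenez and Moosa proved it in differentially closed fields \cite{FJM}. Most recently, Karhum\"aki and Ramsey proved it for algebraic groups in every characteristic and deduced it from the Cherlin--Zilber conjecture, which remains open \cite{KR}. To my knowledge, no case $n\ge3$ was known unconditionally.

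\subsection*{Method}
The strategy comes from Wiscons's work on Moufang sets of odd type \cite{W}. There the fixed points of an element of a stabilizer form a smaller Moufang set, which is projective by induction. These projective pieces are then played against the action of a four-group on a group without involutions. We do the same with the fixed points of involutions and $2$-tori in a generically multiply transitive action.

The obstacle is that a generic orbit may meet a smaller set non-generically, since there is no topology in which it is open. So it is not clear that a fixed set inherits any generic transitivity. Our main new tool, Theorem~\ref{transfer}, shows that in codimension $c$ at most $(c-1)/2$ degrees of generic transitivity are lost. This is less than the drop in rank, so the induction goes through. The second tool, Proposition~\ref{refl}, finds a reflection in any Weyl group of even order. Together they let us avoid any classification of simple groups of odd or degenerate type.

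\section{Preliminaries}

Our general references are \cite{BN,ABC}. ``Definable'' includes ``interpretable''. We work in a sufficiently saturated group of finite Morley rank, possibly with extra structure. This is harmless, as the conclusion of Theorem~\ref{main} descends to elementary substructures. Morley rank $\rk$ is definable and additive. We write $d(A)$ for the definable hull of a subgroup $A$, and $G^\circ_{\bar a}$ for the connected component of the pointwise stabilizer of $\bar a$.

An orbit of a connected group has Morley degree $1$. A definable subset of a set of degree $1$ is \emph{generic} if it has full rank. Suppose that $G$ is generically $t$-transitive on a set $X$ of degree $1$. For $k\le t$ we write $\OO_k$ for the generic orbit on $X^k$. It is invariant under permutations of the coordinates and projects onto $\OO_j$ for $j\le k$. If $\bar a\in\OO_k$, then the setwise stabilizer of $\bar a$ induces $\Sym(k)$ on it, and $G^\circ_{\bar a}$ is transitive on the generic set $\{\bar b:(\bar a,\bar b)\in\OO_t\}$.

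\begin{fact}[\cite{BN,ABC,PW}]\label{general}
The following hold in finite Morley rank.
\begin{enumerate}
\item A $2$-element of a definable quotient lifts to a $2$-element. In a group without involutions every element has a unique square root.
\item Sylow $2$-subgroups are conjugate, and they map onto Sylow $2$-subgroups of definable quotients. Maximal $2$-tori (divisible abelian $2$-subgroups) are conjugate and have finite Pr\"ufer rank.
\item An infinite field has no proper infinite definable subfield and no nontrivial definable group of automorphisms.
\item (Hrushovski) A connected, faithful, transitive group on a set of rank $1$ is regular, or is $\AGL_1(K)$ or $\PGL_2(K)$ in its natural action.
\end{enumerate}
\end{fact}

A group has \emph{$2^\perp$ type} if it has no infinite elementary abelian $2$-subgroup. Its Sylow $2$-subgroups are then finite extensions of maximal $2$-tori, and its definable sections also have $2^\perp$ type. A \emph{decent torus} is the definable hull of a divisible abelian torsion group.

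\begin{fact}\label{tori}
Let $G$ be connected and let $T$ be a maximal $2$-torus of $G$.
\begin{enumerate}
\item The \emph{Weyl group} $W=N_G(T)/C_G(T)$ is finite \cite{BN}.
\item The centralizer of a decent torus, and hence of a $2$-torus, is connected \cite[Theorem~1]{AB}.
\item If $G$ has $2^\perp$ type, then every $2$-element of $G$ lies in a $2$-torus, and every $2$-element of $C_G(T)$ lies in $T$ \cite[Theorem~3 and its corollary]{BuC}.
\end{enumerate}
\end{fact}

If $S$ and $S^g$ are subtori of $T$, then conjugation by $g$ agrees on $S$ with an element of $W$. Indeed $T$ and $T^{g^{-1}}$ are conjugate in $C_G(S)$. We refer to this as \emph{control of fusion}.

The next lemma follows ideas of \cite{BC}.

\begin{lemma}\label{free}
Let $G$ be connected, faithful and transitive on $X$.
\begin{enumerate}
\item No element $g\ne1$ fixes a generic subset of $X$ pointwise.
\item Let $1=D_0\le\dots\le D_k$ be connected definable abelian subgroups. Suppose that $D_k$ has finitely many involutions and that each $D_i/D_{i-1}$ has an involution. Then $D_k$ has an orbit of rank at least $k$.
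\end{enumerate}
\end{lemma}

\begin{proof}
(1) The elements with a generic fixed set form a definable normal subgroup $N$. The set $\{(g,x)\in N\times X:gx\neq x\}$ has rank less than $\rk N+\rk X$. By transitivity its fibres over $X$ all have the same rank. Thus $\rk(N\setminus N_x)<\rk N$, which forces $N=N_x$, for every $x$.

(2) By (1) there is a point $x$ fixed by no involution of $D_k$. If $\rk D_ix=\rk D_{i-1}x$, then $D_i=D_{i-1}(D_i)_x$ by connectedness. Then $D_i/D_{i-1}$ is a quotient of a group without involutions, a contradiction.
\end{proof}

Part (2) of the next lemma is a weak form of a theorem of Deloro \cite{D}.

\begin{lemma}\label{cent}
Let $G$ be connected of $2^\perp$ type.
\begin{enumerate}
\item Let $S\le G$ be a $2$-torus or a group of order $2$. In any transitive definable $G$-set, $C_G^\circ(S)$ has finitely many orbits on the fixed points of $S$.
\item If $z$ is an involution, then $C_G(z)/C_G^\circ(z)$ is a $2$-group.
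\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $C_G(S)$-orbits on the fixed points of $S$ in $G/H$ correspond to the $H$-conjugacy classes of embeddings $S\to H$ of the form $s\mapsto s^g$. If $S$ is a torus, each class has a member with image in a fixed maximal $2$-torus $T_H$ of $H$. By control of fusion there are finitely many such embeddings.

If $|S|=2$, it suffices to show that a finite extension of $T_H$ has finitely many classes of involutions. Let $w$ be an involution in it. The involutions in $T_Hw$ have the form $tw$, where $t$ lies in the group $I$ of elements of $T_H$ inverted by $w$. Conjugation by $I$ multiplies $t$ by an arbitrary square in $I$, and $I/I^2$ is finite.

(2) Let $T$ be a maximal $2$-torus containing $z$. By the Frattini argument and the connectedness of $C_G(T)$, the group $C_G(z)/C^\circ_G(z)$ is a quotient of $C_W(z)$. Suppose $w\in C_W(z)$ has odd order $k$. The image $S$ of the endomorphism $1+w+\dots+w^{k-1}$ of $T$ is a $2$-torus. It contains $z$ and is centralized by $w$. So the representatives of $w$ lie in the connected group $C_G(S)\le C_G^\circ(z)$.
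\end{proof}

\section{Passing generic transitivity to a smaller orbit}

\begin{theorem}\label{transfer}
Let $G$ be connected, transitive and generically $l$-transitive on a set $X$ of rank $n$. Let $Y$ be an orbit of rank $n-c$, with $c\geq1$, of a connected definable subgroup $C$. If $Y^l\cap\OO_l\ne\emptyset$, then $Y^k\cap\OO_k$ is generic in $Y^k$ whenever
\[1\le k\le l-\lfloor (c-1)/2\rfloor.\]
\end{theorem}

\begin{proof}
Fix $(x_1,\dots,x_l)\in Y^l\cap\OO_l$, and add constants for a small model over which all these data are defined. Let $g$ be generic in $G$, and let $b$ be the element $gC$ of $G/C$. The set $gY$ is $b$-definable of degree $1$. Let $q$ be its generic type over $\acl(b)$.

Choose independent generic points $y_0,y_1,\dots$ of $Y$ over $g$, and put $a_i=gy_i$. This is a Morley sequence in $q$, so it is an indiscernible set over $\acl(b)$. Put
\[r_k=\rk(a_0/a_1,\dots,a_k).\]
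Then $n=r_0\ge r_1\ge\dots\ge n-c$. For every $N$ we have
\[\sum_{k<N}r_k=\rk(a_1,\dots,a_N)\le\rk(b)+N(n-c),\]
so $r_k=n-c$ for large $k$. Let $\tau\geq1$ be least with $r_\tau<n$. Let $j\ge\tau$ be least with $r_j=r_{j+1}$, and write $r_j=n-d$. Thus $1\le d\le c$.

For a finite set $I$ of positive integers, let $p_I$ be the global nonforking extension of the strong type of $a_0$ over $a_I=(a_i)_{i\in I}$. If $I\subset J$ with $|I|=j$ and $|J|=j+1$, then $p_I=p_J$ because $r_j=r_{j+1}$. Any two $j$-sets are linked by successive exchanges of one element, so $p_I$ is the same type $p$ for all $j$-sets $I$. Let $e$ be the canonical base of $p$; by $\omega$-stability we may take it to be a single imaginary.

We have $e\in\acl(a_I)$ for every $j$-set $I$. For disjoint $I,I'$ the tuples $a_I,a_{I'}$ are independent over $b$, so $e\in\acl(b)$. Moreover
\[\rk(a_0/e)=\rk(a_0/e,a_1,\dots,a_j)=n-d.\]
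By indiscernibility over $e$, it follows that $\rk(a_1,\dots,a_j/e)=j(n-d)$. Hence
\begin{equation}\label{upper}
\rk(e)=\sum_{k<j}\bigl(r_k-(n-d)\bigr)\le\tau d+\frac{d(d-1)}2.
\end{equation}
Indeed the first $\tau$ summands equal $d$, and the others are distinct integers between $1$ and $d-1$.

On the other hand, $g$ is generic in the coset $gC$ over $b$. So each $gx_i$ realizes $q$, and therefore $\rk(gx_i/e)=n-d$. The tuple $(gx_1,\dots,gx_l)$ is generic in $\OO_l$, so
\[ln\le\rk(e)+l(n-d).\]
Thus $\rk(e)\ge ld$, and \eqref{upper} gives $\tau\ge l-(d-1)/2\ge l-(c-1)/2$.

For $k$ as in the statement we therefore have $k\le\tau$. Then $(a_1,\dots,a_k)$ has rank $kn$ and lies in $\OO_k$. So does its translate $(y_1,\dots,y_k)$, which is generic in $Y^k$.
\end{proof}

\begin{corollary}\label{inherit}
In Theorem~\ref{transfer}, suppose also that $G$ has $2^\perp$ type, that $C=C_G^\circ(S)$ where $S$ is a $2$-torus or has order $2$, and that $Y\subseteq\Fix(S)$. Then $C$ is generically $k$-transitive on $Y$ for the same values of $k$.
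\end{corollary}

\begin{proof}
By Lemma~\ref{cent}(1) applied to $\OO_k$, the generic set $Y^k\cap\OO_k$ is a finite union of $C$-orbits.
\end{proof}

\section{Reflections in Weyl groups}

For a $2$-torus $T$ put $V(T)=\operatorname{Hom}(\mathbb Z(2^\infty),T)\otimes_{\mathbb Z_2}\QQ_2$. Its dimension is the Pr\"ufer rank of $T$. Its subspaces correspond to the subtori of $T$, and automorphisms of $T$ act faithfully on it. A \emph{reflection} is an involution whose $(-1)$-eigenspace is a line, called its \emph{root line}.

\begin{proposition}\label{refl}
Let $G$ be connected of $2^\perp$ type, with maximal $2$-torus $T$ and Weyl group $W$.
\begin{enumerate}
\item If $|W|$ is even, then $W$ contains a reflection of $V(T)$.
\item Let $V_r$ be the span of the root lines of the reflections in $W$. Then the kernel of the action of $W$ on $V_r$ has odd order.
\end{enumerate}
\end{proposition}

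\begin{proof}
(1) Take a counterexample of minimal rank. The image $\bar T$ of $T$ in $G/Z(G)$ is a maximal $2$-torus. As $T$ is the unique maximal $2$-torus of $TZ(G)$, the group $N_G(T)$ maps onto the normalizer of $\bar T$. By Maschke's theorem, $V(T)$ is the direct sum of a trivial $W$-module and a copy of $V(\bar T)$. So $G/Z(G)$ is again a counterexample. By minimality $Z(G)$ is finite, and then $G/Z(G)$ is centreless. We may thus assume $Z(G)=1$.

For an involution $z\in T$, the group $C_G^\circ(z)$ is proper and contains $T$. Its Weyl group is a subgroup of $W$, so it has odd order by minimality. With Fact~\ref{tori}(3) this gives:
\begin{itemize}
\item[($*$)] for every involution $z\in T$, each $2$-element of $C_G^\circ(z)\cap N_G(T)$ lies in $T$.
\end{itemize}

Let $w\in N_G(T)$ be a $2$-element representing an involution of $W$. If $w$ centralized a subtorus $S\ne1$, then $w\in C_G(S)\le C_G^\circ(z)$ for any involution $z\in S$, contrary to ($*$). Hence $-1$ is the only involution of $W$. It is not a reflection, so the group $\Omega=\{t\in T:t^2=1\}$ has order at least $4$.

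Let $T'$ be a maximal $2$-torus containing $w$. We have $w^2\in T$. If $w^2\ne1$, then the involution $z$ of $\langle w\rangle$ lies in $T$, and $w\in T'\le C_G^\circ(z)$, contrary to ($*$). So $w$ is an involution, and it centralizes $\Omega$. Embed $\Omega$ in a Sylow $2$-subgroup of $C_G(w)$. After conjugating $T'$ in $C_G(w)$, we may assume that $\Omega$ normalizes $T'$. The Weyl group of $T'$ has only one involution, so some involution $z\in\Omega$ centralizes $T'$. Again $w\in T'\le C_G^\circ(z)$, contrary to ($*$).

(2) Let $T_r$ be the subtorus corresponding to $V_r$. The kernel is the Weyl group of the connected group $C_G(T_r)$, and it contains no reflection. Apply (1).
\end{proof}

We also need a lemma on finite groups. By the Clark--Ewing classification, an irreducible finite reflection group over $\QQ_2$ is either the Weyl group of a root system in its reflection representation, or $G_{24}\cong \mathbb Z/2\times\GL_3(2)$ in dimension $3$; see \cite{CE} and \cite[Proposition~7.8]{DW}. All these groups are absolutely irreducible. We use the following data from \cite{Atlas}.
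\begin{itemize}
\item $W(E_7)/\{\pm1\}=\Sp_6(2)$ has order $36\cdot 8!$. Its maximal subgroups of index at most $36$ are $\mathrm U_4(2){:}2$, of index $28$ and order prime to $7$, and one class of $\Sym(8)$.
\item $W(E_8)/\{\pm1\}=\Omega_8^+(2){:}2$ has one class of subgroups $\Sym(9)$. The simple group $\Omega^+_8(2)$ has order $480\cdot9!$. Its maximal subgroups of index at most $960$ are isomorphic to $\Sp_6(2)$, $2^6{:}\Alt(8)$ and $\Alt(9)$, of indices $120$, $135$ and $960$.
\end{itemize}

\begin{lemma}\label{finite}
Let $n\ge3$ and let $V$ be a $\QQ_2$-space of dimension at most $n$. Let $\Gamma\le\GL(V)$ be finite, and suppose that the root lines of its reflections span $V$. Suppose that $\Delta\le\Gamma$ has a surjective homomorphism $\pi:\Delta\to\Sym(n+1)$. Then $\dim V=n$ and $\Delta$ is irreducible. Moreover there is $\Delta_0\le\Delta$ such that
\begin{enumerate}
\item $V$ is the direct sum of a trivial $\Delta_0$-module of dimension $1$ and an irreducible one;
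\item $\pi(\Delta_0)$ has an orbit of length at least $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=3$. A finite subgroup of $\GL_2$ in characteristic $0$ either has cyclic or dihedral image in $\PGL_2$, and is then metabelian, or contains a quaternion group of order $8$. The latter is impossible over $\QQ_2$, which does not split Hamilton's quaternions. As $\Sym(4)$ is not metabelian, $\Delta$ is irreducible of dimension $3$. Let $\Delta_0$ be generated by a $3$-element mapping to a $3$-cycle. Its nontrivial irreducible representations over $\QQ_2$ have even dimension, which gives (1).

Now let $n\ge4$, so that $\Alt(n+1)$ is simple. The reflections of $\Gamma$ generate a product of at most $n$ irreducible reflection groups $\Gamma_i$, acting on $V=\bigoplus V_i$. The group $\Gamma$ permutes the $V_i$. Since $\Alt(n+1)$ is not a section of $\Sym(n)$, it is a section of the group $\Gamma_i^+$ induced on some $V_i$ by its stabilizer in $\Gamma$.

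The centralizer of $\Gamma_i$ in $\Gamma_i^+$ lies in $\{\pm1\}$. This excludes $G_{24}$, whose automorphism group has order prime to $5$. So $\Gamma_i$ is a Weyl group. An automorphism of $\Gamma_i$ induced by $\Gamma_i^+$ preserves the reflection character. It is therefore realized in the real reflection representation, and so is an inner automorphism composed with a symmetry of the Coxeter diagram. Thus $\Gamma_i^+/\Gamma_i$ is solvable, and $\Alt(n+1)$ is a section of $\Gamma_i$.

The rank $r$ of $\Gamma_i$ is at most $n$. In types $B_r$ and $D_r$, every nonabelian simple section is a section of $\Sym(r)$. The groups $W(G_2)$ and $W(F_4)$ are solvable, and $|W(E_6)|$ is prime to $7$. By the indices listed above, $\Alt(9)$ is not a section of $W(E_7)$, and $\Alt(10)$ is not a section of $W(E_8)$. Hence $r=n$, $V=V_i$, and the type is $A_n$, $E_7$ or $E_8$. In these types diagram symmetries are inner, so $\Gamma\le\{\pm1\}\Gamma_i$.

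In types $E_7$ and $E_8$, the image of $\Delta$ modulo $\{\pm1\}$ still maps onto $\Sym(n+1)$. The lists above show that this image is $\Sym(n+1)$, and that it is conjugate to the image of the subsystem group $W(A_n)$. So in all cases we may assume $\Delta\le\{\pm1\}\times W(A_n)$. Then $\Delta$ contains $\Alt(n+1)$ in its standard irreducible representation. The subgroup $\Delta_0=\Alt(n)$ satisfies (1). It satisfies (2) because $\pi$ is injective on $\Alt(n+1)$, and every faithful action of $\Alt(n)$ has an orbit of length at least $n$.
\end{proof}

\section{The induction, and groups of even type}\label{setup}

We prove Theorem~\ref{main} by induction on $n$. By Fact~\ref{general}(4) and \cite[Theorem~A]{AW1} we may assume $n\ge3$. Note that $\rk G\ge n(n+2)$.

We may also assume that \emph{$G_x$ is connected}. Indeed, the finite cover $G/G_x^\circ$ of $X$ satisfies the hypotheses of the theorem. If it is a projective space, then $G_x^\circ$ is self-normalizing, and so equals $G_x$.

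The next proposition essentially follows the reduction in \cite{KR}.

\begin{proposition}
The theorem holds for $G$ if $G$ is not of $2^\perp$ type.
\end{proposition}

\begin{proof}
We use four known results.
\begin{enumerate}
\item[(a)] A connected, definably primitive, generically $2$-transitive group has odd or even type \cite[Lemma~5.8]{BC}. So if it is not of $2^\perp$ type, it has no nontrivial $2$-torus.
\item[(b)] A definably primitive, generically $(n+1)$-transitive group on a set of rank $n$ with a nontrivial abelian normal subgroup is $\AGL_n(K)$ acting on $K^n$ \cite[Corollary~3]{BB}.
\item[(c)] Suppose a connected group has no nontrivial $2$-torus and no nontrivial abelian normal subgroup. Then it is a direct product of a group without involutions and simple algebraic groups over algebraically closed fields of characteristic $2$ \cite[Proposition~X.2]{ABC}.
\item[(d)] Theorem~\ref{main} holds for actions definable in a pure algebraically closed field \cite[Theorem~2.9(a)]{KR}.
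\end{enumerate}

Put $H=G_x$. By induction, $G$ has no generically $(n+2)$-transitive action on an infinite coset space of rank less than $n$. So $H$ has finite index in every proper definable subgroup containing it, and $N_G(H)$ is a maximal definable subgroup. The kernel $Z$ of the action on $G/N_G(H)$ is finite, hence central. The group $\bar G=G/Z$ is definably primitive and generically $(n+2)$-transitive on this set of rank $n$.

By (a) and (b), result (c) applies to $\bar G$. If $\bar G$ were a direct product of two nontrivial definable factors, both would be transitive and hence regular, giving $\rk G=2n$. So $\bar G$ is a simple algebraic group over a definable field $K$ of characteristic $2$.

Suppose that the image $\bar H$ of $H$ is Zariski dense. Then so is each of its nontrivial normal subgroups, so (c) applies to $\bar H$. Being generically $2$-transitive, $\bar H$ has an involution. It therefore has a dense definable subgroup $N$ that is a simple algebraic group over some field $K_1$. By Borel--Tits \cite[Theorem~(A)]{BT}, the inclusion $N\to\bar G$ is induced by a field embedding $\varphi:K_1\to K$ followed by an isogeny. On a root subgroup it has the form $t\mapsto\lambda\varphi(t)^{q}$ with $q$ a power of $2$. Hence $\varphi(K_1)$ is definable and equals $K$. Then $N=\bar G$, which is absurd.

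So the Zariski closure $J$ of $\bar H$ is proper. The variety $\bar G/J$ has dimension between $1$ and $n$, and $\bar G$ has a dense orbit on its $(n+2)$nd power. By (d), $\bar G=\PGL_{n+1}(K)$ and $\bar G/J=\PP^n(K)$. Comparing ranks gives $\rk K=1$ and $J=\bar H$.

Finally, $H\cap Z=1$ by faithfulness, so $H\cong\bar H$. Let $D\le H$ correspond to a maximal algebraic torus of $\bar H$. It is a decent torus, and $C_G(D)=D\times Z$. By Fact~\ref{tori}(2), $Z=1$.
\end{proof}

\emph{From now until the end of Section~\ref{geometry}, $G$ has $2^\perp$ type.} We use the inductive hypothesis in the following form. Suppose a connected definable subgroup of $G$ is transitive and generically $k$-transitive on a set $Y$ of rank $y$, where $1\le y<n$. Then $k\le y+2$. If $k=y+2$, the subgroup induces $\PGL_{y+1}(K)$ on $Y=\PP^y(K)$, and we call $Y$ \emph{projective}.

Such a field $K$ has rank $1$ and characteristic different from $2$. A nontrivial connected definable subgroup of $(K^\times)^r$ therefore projects onto some factor, and we obtain:
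\begin{equation}\label{inv}
\text{every nontrivial connected definable subgroup of $(K^\times)^r$ has an involution.}
\end{equation}

\section{Fixed sets through $n$ generic points}

\begin{proposition}\label{dich}
Let $S\le G$ be a nontrivial $2$-torus or a group of order $2$. Put $C=C_G^\circ(S)$, and let $Y\subseteq\Fix(S)$ be a $C$-orbit with $Y^n\cap\OO_n\ne\emptyset$. Then $Y^{n+1}\cap\OO_{n+1}=\emptyset$, and one of the following holds.
\begin{enumerate}
\item[(A)] $Y$ is projective under $C$, of dimension at most $n-2$.
\item[(B)] $\rk Y=n-1$.
\end{enumerate}
In case \textup{(B)}, call the $G$-translates of $Y$ \emph{blocks}. Then the following also hold.
\begin{enumerate}
\item[(i)] Distinct blocks meet in rank at most $n-2$. The set of blocks has rank $n$. Each tuple in $\OO_n$ lies on only finitely many blocks.
\item[(ii)] Let $(a_1,\dots,a_{n+1})\in\OO_{n+1}$ with $a_1,\dots,a_n\in Y$, and put $H=G^\circ_{a_1,\dots,a_{n-1}}$. Then $\Lambda=\{hY:h\in H\}$ has rank $1$, the group $H$ is $2$-transitive on $\Lambda$, and some $Y'\in\Lambda\setminus\{Y\}$ contains $a_{n+1}$.
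\item[(iii)] The connected stabilizer of a tuple in $\OO_{n+1}$ contains an involution.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\rk Y=y=n-c$. The set $Y$ has degree $1$ and more than one point, so $y\ge1$. By Lemma~\ref{free}(1), $c\ge1$.

Suppose $c\ge2$. Then $n-\lfloor(c-1)/2\rfloor\ge y+2$, so Corollary~\ref{inherit} gives (A). If $Y^{n+1}$ met $\OO_{n+1}$, the same corollary would make $C$ generically $(y+3)$-transitive on $Y$, which is impossible. From now on let $c=1$.

\emph{Step 1: distinct blocks meet in rank at most $n-2$.} Let $P=\{g:\rk(gY\cap Y)=n-1\}$, the stabilizer of the generic type of $Y$. Then $S\le C\le P^\circ$. If $h\in P^\circ$ and $a\in Y$ are independent generics, then $ha\in Y$. So $Y$ is generic in the orbit $P^\circ Y$. By Lemma~\ref{free}(1), $S$ lies in the kernel $R$ of $P^\circ$ on this orbit. Lemma~\ref{cent}(1), applied to $P^\circ$ acting on $P^\circ/R$, now gives $P^\circ=CR$. Thus $Y$ is a $P^\circ$-orbit. Since $P$ permutes the $P^\circ$-orbits, it stabilizes $Y$, as required.

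\emph{Step 2: the set of blocks has rank $m\in\{n,n+1\}$.} Suppose that $k\le n+2$ and that $Y^k$ meets $\OO_k$. By Theorem~\ref{transfer}, the intersection is generic in $Y^k$. So the set of pairs $(\bar a,B)$, with $B$ a block and $\bar a\in B^k\cap\OO_k$, has rank $m+k(n-1)$. Hence
\begin{equation}\label{count}
\text{the blocks through a given tuple in $\OO_k$ form a set of rank $m-k$.}
\end{equation}
In particular $m\ge k$, and so $m\geq n$. If $k<m$ and $k\le n+1$, there are infinitely many blocks through the tuple. By Step~1 their union is generic in $X$, so $Y^{k+1}$ meets $\OO_{k+1}$. Thus, for $k\le n+2$, the set $Y^k$ meets $\OO_k$ exactly when $k\le m$. By Corollary~\ref{inherit} and induction, $Y^{n+2}$ does not meet $\OO_{n+2}$. So $m\le n+1$.

\emph{Step 3: a pencil.} Take $(a_1,\dots,a_m)\in Y^m\cap\OO_m$. Put $H=G^\circ_{a_1,\dots,a_{m-1}}$ and $\Lambda=\{hY:h\in H\}$. The blocks in $\Lambda$ cover the generic set $Ha_m$, so $\Lambda$ is infinite. By \eqref{count} it has rank $1$. Let $N$ be the connected component of the kernel of $H$ on $\Lambda$. Every $N$-orbit in $Ha_m$ lies in a block, so it has rank at most $n-1$. Also $\rk H/N\le3$ by Fact~\ref{general}(4).

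\emph{Step 4: $m=n$.} Suppose $m=n+1$. By Corollary~\ref{inherit}, $Y=\PP^{n-1}(K)$ is projective. Choose the tuple in Step~3 generic in $Y^m$, so that $a_1,\dots,a_n$ span $Y$. Then $N$ acts on $Y$ through a subgroup of the diagonal torus $(K^\times)^{n-1}$. Being normal in $H$, it acts in the same way on every block in $\Lambda$.

By Lemma~\ref{free}(1), $N$ is faithful on the union of these blocks. By the descending chain condition, $N$ embeds definably in some $(K^\times)^r$. So $N$ has finitely many involutions, and some $a\in Ha_m$ is fixed by none of them. By \eqref{inv}, $N_a$ is finite, so $\rk N\le n-1$. But $H$ is generically $2$-transitive on $X$. Hence $2n\le\rk H\le n+2$, contrary to $n\ge3$.

Thus $m=n$. This proves (i) and shows that $Y^{n+1}\cap\OO_{n+1}=\emptyset$.

\emph{Step 5: proof of \textup{(ii)} and \textup{(iii)}.} With the notation of (ii), we have $a_{n+1}\in Ha_n$. So $a_{n+1}$ lies on some $Y'\in\Lambda$, and $Y'\ne Y$. By (i), the group $A=G^\circ_{a_1,\dots,a_{n+1}}$ stabilizes $Y$ and $Y'$. It has a generic orbit on $X$, so by Step~3 it acts nontrivially on $\Lambda$. By Fact~\ref{general}(4), $H$ induces $\PGL_2(K')$ on $\Lambda$ for a field $K'$ of rank $1$, and $A$ induces the two-point stabilizer $K'^\times$. The characteristic is not $2$, so $A$ has an involution.
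\end{proof}

\section{An involution fixing $n+1$ generic points}

We need an analogue of the Brauer--Wielandt formula; compare \cite{AW3}. It is a numerical form of the four-group generation used in \cite{W}.

\begin{lemma}\label{BW}
Let $A$ be a group of finite Morley rank without involutions, and let a finite elementary abelian $2$-group $E$ act on $A$ by definable automorphisms. For a character $\chi:E\to\{\pm1\}$ put
\[A_\chi=\{a\in A:a^z=a^{\chi(z)}\text{ for all }z\in E\}.\]
Then $\rk A=\sum_\chi\rk A_\chi$.
\end{lemma}

\begin{proof}
Call a definable $E$-invariant set $U\subseteq A$ \emph{good} if it contains $1$ and is closed under inverses, square roots and $(u,v)\mapsto uvu$. If $U$ is good and $z\in E$, then the sets $U^\pm=\{a\in U:a^z=a^{\pm1}\}$ are good. We claim that $(u,v)\mapsto uvu$ is a bijection $U^+\times U^-\to U$. The lemma follows by applying this successively to the members of a basis of $E$.

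Let $a\in U$. The equation $\mu a^{-1}\mu=a^z$ is equivalent to $(\mu a^{-1})^2=a^za^{-1}$, so it has a unique solution in $A$. With $b=a^{1/2}$, this solution is
\[\mu=b\,(b^{-1}a^zb^{-1})^{1/2}\,b\in U.\]
The equation can also be written $a=\mu(a^z)^{-1}\mu$. Applying $z$ shows that $\mu^z$ is a solution too, so $\mu^z=\mu$. Then $u=\mu^{1/2}$ lies in $U^+$, and $v=u^{-1}au^{-1}$ satisfies $v^z=ua^{-1}u=v^{-1}$. Conversely, if $a=uvu$ with $u\in U^+$ and $v\in U^-$, then $u^2$ solves the equation. So $u$ and $v$ are unique.
\end{proof}

\begin{proposition}\label{hasinv}
The connected stabilizer of a tuple in $\OO_{n+1}$ contains an involution.
\end{proposition}

\begin{proof}
Fix $(x_1,\dots,x_{n+2})\in\OO_{n+2}$, and suppose that $A=G^\circ_{x_1,\dots,x_{n+1}}$ has no involutions. Put $x=x_{n+2}$ and $B=A_x$, so that $\rk A-\rk B=n$. Let $N$ and $L$ be the setwise and pointwise stabilizers of $\{x_1,\dots,x_{n+2}\}$. Then $N/L=\Sym(n+2)$, and $N_x$ normalizes $A$ and $B$.

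Let $E\le N_x$ be an elementary abelian $2$-group. Put $n_\chi=\rk A_\chi-\rk B_\chi\ge0$, and call $\chi$ a \emph{weight} if $n_\chi>0$. For $z\in E$, Lemma~\ref{BW} applied to $C_A(z)$ and $C_B(z)$ gives
\begin{equation}\label{weights}
\rk\bigl(C_A(z)x\bigr)=\sum_{\chi(z)=1}n_\chi .
\end{equation}
Taking $z=1$ gives $\sum n_\chi=n$, so there are at most $n$ weights. If $z\ne1$, the orbit $C_A(z)x$ lies in $\Fix(z)$ and has rank less than $n$. So the kernels of the weights have trivial intersection.

\emph{Step 1: $L$ has no involutions.} As $B$ has finite index in $L$, a Sylow $2$-subgroup $Q$ of $L$ is finite. Suppose $Q\ne1$, and let $E=\{z\in Z(Q):z^2=1\}$. By the Frattini argument, $M=N_N(Q)$ maps onto $\Sym(n+2)$. The group $M_x$ permutes the weights of $E$, and an element fixing all of them centralizes $E$. Thus
\[|M_x:C_{M_x}(E)|\le n!<(n+1)!.\]
So the image of $C_M(E)$ is a nontrivial normal subgroup of $\Sym(n+2)$, and it contains $\Alt(n+2)$.

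Take $z\in E\setminus\{1\}$. By Lemma~\ref{cent}(2), the image of $N\cap C_G^\circ(z)$ also contains $\Alt(n+2)$. So all the $x_i$ lie in one $C_G^\circ(z)$-orbit in $\Fix(z)$. This contradicts Proposition~\ref{dich}.

\emph{Step 2: transpositions.} Lift $(1\,2)$ to a $2$-element $s\in N$. By Step~1 it is an involution. Any involution $ks$ with $k\in L$ equals $k^{1/2}sk^{-1/2}$, so the involutions of $Ls$ are conjugate under $L$. Hence $C_N(s)$ maps onto the centralizer of $(1\,2)$. By Lemma~\ref{cent}(2), $N\cap C_G^\circ(s)$ induces at least $\Alt(n)$ on $x_3,\dots,x_{n+2}$. This group is transitive, as $n\ge3$.

Proposition~\ref{dich} therefore applies to $Y=C_G^\circ(s)x$. Case (B) is excluded by (iii), so $Y$ is projective of dimension at most $n-2$. One of the $n$ points $x_3,\dots,x_{n+2}$ then lies in the span of the others. By transitivity each of them does. So $x$ lies in the span of $x_3,\dots,x_{n+1}$.

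The group $C_A^\circ(s)$ fixes $x_3,\dots,x_{n+1}$, so it acts diagonally on their span. It has no involutions, so by \eqref{inv} it acts trivially there. Thus $C_A(s)x$ is finite.

Now lift $(3\,4)$ to an involution $s'\in C_N(s)$. It fixes $x$, since $n+2\ge5$, and the same argument shows that $C_A(s')x$ is finite. By \eqref{weights}, every weight of the four-group $\langle s,s'\rangle$ has $\chi(s)=\chi(s')=-1$. So $ss'$ lies in the kernel of every weight, a contradiction.
\end{proof}

\section{A projective hyperplane}

Fix $(x_0,\dots,x_n)\in\OO_{n+1}$, and let $T_1$ be a maximal $2$-torus of its stabilizer. By Proposition~\ref{hasinv} and Fact~\ref{tori}(3), $T_1\ne1$. Let $T\ge T_1$ be a maximal $2$-torus of $G$, with Weyl group $W$, and put $D=d(T)$. The group $D$ is divisible abelian, so its $2$-torsion subgroup is exactly $T$.

\begin{proposition}\label{hyper}
We have $T_1=T$, and $\Fix(D)$ is finite. After renumbering the $x_i$, there is a subtorus $S\le T$ of Pr\"ufer rank $1$ such that $Y=C_G(S)x_1$ has the following properties.
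\begin{enumerate}
\item $Y$ contains $x_1,\dots,x_n$ and satisfies case \textup{(B)} of Proposition~\ref{dich}.
\item $S$ is the largest subtorus of $T$ acting trivially on $Y$, and $D$ has a generic orbit on $Y$.
\item If $P$ is the setwise stabilizer of $Y$, then $P^\circ$ induces $\PGL_n(K)$ on $Y=\PP^{n-1}(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: $\Sym(n+1)$ is a section of $W$.} Let $M$ be the normalizer of $T_1$ in the setwise stabilizer of $\{x_0,\dots,x_n\}$. By the Frattini argument, $M$ induces $\Sym(n+1)$ on these points. It preserves the relation of lying in the same orbit of the connected group $C_G(T_1)$. By Proposition~\ref{dich} the points are not all in one orbit, so they are in pairwise distinct orbits. Hence $C_M(T_1)$ fixes each $x_i$, and $M/C_M(T_1)$ maps onto $\Sym(n+1)$.

Let $W_1\le W$ consist of the elements that preserve $T_1$ and act on it as some element of $M$ does. By control of fusion, $W_1$ maps onto $M/C_M(T_1)$. This gives a surjection $\pi:W_1\to\Sym(n+1)$. The group $\Sym(n+1)$ has no nontrivial normal subgroup of odd order. By Proposition~\ref{refl}(2), $\pi$ therefore factors through the image $\Delta$ of $W_1$ in $\GL(V_r)$.

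\emph{Step 2: $D$ has a generic orbit.} Choose reflections $w_1,\dots,w_\rho\in W$ such that $V_r$ is the direct sum of their root lines. Put
\[D_i=[D,w_1]\cdots[D,w_i].\]
This is the image of $D^i$ under a definable homomorphism, so it is definable and connected. By lifting of $2$-elements, its $2$-torsion subgroup is $[T,w_1]\cdots[T,w_i]$, of Pr\"ufer rank $i$. By Lemma~\ref{free}(2), $D_\rho$ has an orbit of rank at least $\rho$. So $\rho\le n$.

Lemma~\ref{finite} now applies, with $\Gamma$ the image of $W$ in $\GL(V_r)$. It gives $\rho=n$, so $D_n$ has a generic orbit on $X$. The group $C_G(D_n)$ preserves this orbit. An element of $C_G(D_n)$ fixing one point of the orbit fixes all of it, and so is trivial. Thus $C_G(D_n)=D_n$. It follows that $D=D_n=C_G(T)$ and $V_r=V(T)$.

Since $\Delta=W_1$ is irreducible and preserves $T_1\ne1$, we get $T_1=T$. By Lemma~\ref{cent}(1), $D$ has finitely many orbits on $\Fix(T)=\Fix(D)$, so this set is finite.

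\emph{Step 3: proof of \textup{(1)}.} Take $\Delta_0$ from Lemma~\ref{finite}, and let $S$ be the subtorus corresponding to its fixed line. The elements of $M$ inducing $\Delta_0$ lie in the connected group $C=C_G(S)$. After renumbering, $x_1,\dots,x_n$ therefore lie in one $C$-orbit $Y\subseteq\Fix(S)$.

Suppose a group of projective transformations fixes each point of a dependent set of distinct points. A minimal dependent subset is a projective frame of its span, so the group fixes that infinite span pointwise. Now $D\le C$ fixes $x_1,\dots,x_n$ and has finitely many fixed points. This excludes case (A) and proves (1).

\emph{Step 4: proof of \textup{(2)}.} The largest subtorus of $T$ acting trivially on $Y$ is $\Delta_0$-invariant and contains $S$. It is not $T$, since $Y$ is infinite. By Lemma~\ref{finite}(1) it equals $S$. So the Pr\"ufer ranks of the groups induced on $Y$ by $1,D_1,\dots,D_n$ rise from $0$ to $n-1$ in steps of at most $1$. Apply Lemma~\ref{free}(2) to a subchain, inside the group induced by $C$. It shows that $D$ has an orbit of rank $n-1$ on $Y$.

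\emph{Step 5: proof of \textup{(3)}.} By Corollary~\ref{inherit}, $P^\circ$ is generically $n$-transitive on $Y$. A generic tuple $\bar a\in Y^n$ lies in $\OO_n$, by Theorem~\ref{transfer}. By Proposition~\ref{dich}(i), $G^\circ_{\bar a}\le P^\circ$. The group $G^\circ_{\bar a}$ contains a maximal $2$-torus of $G$, which is conjugate to $T$ in $P^\circ$. So it contains a $P^\circ$-conjugate of $D$, and has a generic orbit on $Y$. Thus $P^\circ$ is generically $(n+1)$-transitive on $Y$, and induction gives (3).
\end{proof}

\section{The projective space}\label{geometry}

Keep the notation of Proposition~\ref{hyper}. The collinear triples in $Y$ form the unique non-generic $P^\circ$-orbit on triples of distinct points, so $P$ preserves the lines of $Y$. Each block therefore has a well-defined structure of projective space of dimension $n-1\ge2$. By a \emph{line} we mean a subset of $X$ that is a line of some block.

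\begin{lemma}\label{lines}
For each line $\ell$, the set of blocks having $\ell$ as a line has rank at least $n-2$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{dich}(ii) to $(x_1,\dots,x_n,x_0)$ to obtain $H$, $\Lambda$ and $Y'$. Put $\bar x=(x_1,\dots,x_{n-1})$. Let $P'$ be the stabilizer of $Y'$, and let $J=(P\cap P')^\circ$. By Proposition~\ref{dich}(i), $D\le J$.

By conjugacy of maximal $2$-tori in $P'$, we can write $Y'=gY$ with $g\in N_G(T)$. Then $S'=gSg^{-1}\le T$ fixes $Y'$ pointwise, and $Y'$ is a $C_G(S')$-orbit. We have $S'\ne S$, because $Y$ and $Y'$ are distinct and both contain $x_1$. By Proposition~\ref{hyper}(2), $S'$ acts nontrivially on $Y$.

As $H$ is $2$-transitive on $\Lambda$, the $G$-orbit of $(\bar x,Y,Y')$ has rank at least $n(n-1)+2$. The orbit of $(Y,Y')$ has rank at most $2n$. Therefore
\begin{equation}\label{J}
\rk(J\bar x)\ge(n-1)(n-2).
\end{equation}
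Now $J\bar x\subseteq(Y\cap Y')^{n-1}$ and $\rk(Y\cap Y')\le n-2$. So $Y\cap Y'$ and all the orbits $Jx_i$, for $1\le i\le n-1$, have rank exactly $n-2\ge1$.

Since $\Fix(D)$ is finite, $x_1,\dots,x_n$ are independent in $Y$. Since $D$ has a generic orbit on $Y$, it induces the full diagonal torus for this basis. The fixed set of $S'$ in $Y$ contains $Y\cap Y'$, so it consists of a hyperplane $\Pi$ and one further point. No other hyperplane of $Y$ meets $Y\cap Y'$ in rank $n-2$, so $J$ stabilizes $\Pi$. The infinite orbits $Jx_i$ meet $\Pi$ and so lie in it. Thus $\Pi$ is the span of $\bar x$.

By \eqref{J}, $J\bar x$ is generic in $\Pi^{n-1}$. The stabilizer $J_{\bar x}$ contains $D$, which has a generic orbit on $\Pi$. So $J$ induces on $\Pi$ a subgroup of $\PGL_{n-1}(K)$ of rank at least $n(n-2)$, that is, the whole group. In particular $\Pi=Jx_1$.

Some element of $H$ interchanges $Y$ and $Y'$. It normalizes $J$ and fixes $x_1$, so it stabilizes $\Pi$. Hence $\Pi$ is also a hyperplane of $Y'$, on which $J$ induces the full projective group. The two blocks give $\Pi$ the same lines. For $n=3$ this is because $\Pi$ is itself a line. For $n\geq4$ it is because collinearity is determined by the $J$-orbits on triples.

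The stabilizer of $Y$ in $H$ preserves $\Pi$ and is transitive on $\Lambda\setminus\{Y\}$. So $\Pi$ is a hyperplane, with the same lines, of infinitely many blocks. By the transitivity of $P^\circ$ on hyperplanes, the same holds for every hyperplane of $Y$.

Finally, we may assume that $\ell$ is a line of $Y$. The hyperplanes of $Y$ containing $\ell$ form a family of rank $n-3$. By Proposition~\ref{dich}(i), a block other than $Y$ contains only finitely many hyperplanes of $Y$. So $\ell$ is a line of a family of blocks of rank at least $(n-3)+1$.
\end{proof}

\begin{lemma}\label{coplanar}
Any two distinct lines with a common point are lines of a common block.
\end{lemma}

\begin{proof}
The pairs consisting of a block and one of its lines form a set of rank $n+2(n-2)$. By Lemma~\ref{lines}, the set of lines has rank at most $2n-2$. So the set $\LL_x$ of lines through a point $x$ has rank at most $n-1$.

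Since $P^\circ$ is $2$-transitive on $Y$, the connected group $G_x$ is transitive on
\[F=\{(\ell,z):\ell\in\LL_x,\ z\in\ell\setminus\{x\}\},\]
which has rank at most $n$. As $Y^2$ meets $\OO_2$, the projection $(\ell,z)\mapsto z$ maps $F$ onto the generic $G_x$-orbit in $X$. Hence $\rk F=n$, this projection has finite fibres, and $\rk\LL_x=n-1$.

The group $G_x$ is generically $(n+1)$-transitive on $X$. It is therefore generically $(n+1)$-transitive on $F$, and so on $\LL_x$. By induction $\LL_x$ is projective, so $G_x$ is $2$-transitive on it. Some pair of distinct lines through $x$ are lines of a common block, so every pair are.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
By Lemma~\ref{coplanar}, two distinct lines have at most one common point, and ``equal or collinear'' is an equivalence relation on $X$. Its classes are generic and $X$ has degree $1$, so there is only one class. Thus any two points lie on a unique line, and blocks are subspaces. Lemma~\ref{coplanar} also gives Veblen's axiom, since it holds in each block.

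So $X$ is a projective space, with $Y$ as a proper subspace. Lines have rank $1$, so the span of $k+1$ independent points is definable of rank $k$. Hence $X$ has dimension $n\ge3$. By the Veblen--Young theorem it is Desarguesian. Its coordinate field is that of $Y$, and a choice of frame identifies $X$ definably with $\PP^n(K)$.

The group $G$ acts by collineations, hence by semilinear maps. The associated action on $K$ is definable, so it is trivial by Fact~\ref{general}(3). Thus $G\le\PGL_{n+1}(K)$. The latter group is connected of rank $n(n+2)\le\rk G$, so equality holds.
\end{proof}

\section{The corollaries}

\begin{proof}[Proof of Corollary~\ref{bound}]
Suppose $t\ge n+3$. The set has degree $1$ by \cite[Lemma~1.8]{BC}, so $G^\circ$ is generically $t$-transitive. Apply Theorem~\ref{main} to the group induced by $G^\circ$ on its generic orbit. That group has rank $n(n+2)<nt$, a contradiction.
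\end{proof}

\begin{proof}[Proof of Corollary~\ref{base}]
We use the orbit argument of Borovik and Cherlin \cite[\S2]{BC}, which we recall. Let $a_0,a_1,\dots$ be independent generic points, and let $o_k$ be the rank of the orbit $G^\circ_{a_1,\dots,a_k}a_0$. The sequence $(o_k)$ is nonincreasing. We claim that $o_k=o_{k+1}>0$ implies $o_k=n$.

Indeed, as in the proof of Theorem~\ref{transfer}, the generic type $p$ of $G^\circ_{a_I}a_0$ is then the same for all $k$-sets $I$ of positive integers. So $p$ is based on $\acl(a_0)$. Its stabilizer $P$ therefore contains $G^\circ_{\bar a}$ for every $k$-tuple $\bar a$ generic over $a_0$. The normal core of $P$ is an intersection of finitely many conjugates of $P$, so it contains $G^\circ_{\bar a}\neq1$ for sufficiently generic $\bar a$. By primitivity, $P$ is transitive. Hence $p$ is the generic type of the whole set, which proves the claim.

If $G$ is generically $(n+2)$-transitive, the corollary follows from Theorem~\ref{main}. Otherwise $o_{n+1}\le n-1$, and the claim gives $o_{n+i}\le n-i$ for $1\le i\le n$. By Lemma~\ref{free}(1), the stabilizer of $2n$ independent generic points is finite, and that of $2n+1$ is trivial. Finally
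\[\rk G=\sum_k o_k\le n(n+1)+\frac{n(n-1)}2\le\frac{3n(n+1)}2.\qedhere\]
\end{proof}

\end{document}
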